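\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\mc}{\mathcal}
\newcommand{\uin}{u_{\rm in}}
\newcommand{\br}{b_{\rm res}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\title{\bf Resonances of inertial waves and the lifespan\\ of fast rotating fluids in ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fast rotation limit for three-dimensional incompressible fluids in an ellipsoid, with large ill-prepared initial data. For the Euler equations we prove, in every ellipsoid, existence on a time interval independent of the Rossby number and convergence to a resonant system whose geostrophic part is steady. In almost every ellipsoid, and in every spheroid of transcendental aspect ratio rotating about its axis, the lifespan of every smooth solution tends to infinity with the rotation rate. The ball is resonant. There we obtain the same conclusion for generic data and for all axisymmetric data with swirl. We also prove that the Navier-Stokes equations with slip conditions in a rapidly rotating ball are globally regular, for $H^1$ data of any size.

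The proofs rest on quantities which are insensitive to the Coriolis force, on a cancellation of compensated compactness type, and on an arithmetic study of the frequencies of inertial waves. In the ball, the main observation is that almost all frequencies are odd in the $2$-adic sense, so that three of them cannot add up to zero.
\end{abstract}

\noindent{\small{\bf 2020 Mathematics Subject Classification:} 35Q31, 35Q30 (primary); 35B25, 76U05, 33C45, 11R09 (secondary).}

\section{Introduction}

This paper concerns a homogeneous incompressible fluid which fills a rapidly rotating ellipsoid $\Omega\subset\R^3$. This is the basic model for the liquid core of a planet (see \cite{Gr}). If $\ep>0$ denotes the Rossby number and $\nu\ge0$ the viscosity, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu+u\cdot\nabla u+\dfrac1\ep\,e_3\times u+\nabla p=\nu\Delta u,\qquad \dv u=0,\\[1ex]
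(u\cdot{\bf n})_{|\partial\Omega}=0,\qquad u_{|t=0}=\uin .
\end{cases}
\end{equation}
When $\nu>0$ we add a slip condition, see \eqref{eq:slip}. The Coriolis force generates \emph{inertial waves}, which oscillate on the time scale $\ep$. They cannot leave the container and, since the fluid slips on the wall, no Ekman friction removes them as $\ep\to0$. They keep an amplitude of order one and go on interacting. The question we address is whether rotation nevertheless delays or prevents the formation of singularities.

\medbreak
In periodic boxes the question was answered by Babin, Mahalov and Nikolaenko. For almost all periods, the lifespan of smooth solutions of the Euler equations tends to infinity as $\ep\to0$ \cite{BMN1}. For all periods, the Navier-Stokes equations are globally regular when $\ep$ is small \cite{BMN2}; see also \cite{Ga,CDGG}. In the whole space one can use dispersion instead \cite{CDGG,KLT,GPW}. Circular cylinders with walls parallel to the rotation axis were considered in \cite{MNBG}.

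For spheres and ellipsoids the linear theory is well developed. The modes of a spheroid go back to Bryan \cite{Br}, and completeness of the polynomial modes was proved in \cite{IJW,BR,CV}. On the nonlinear side, Greenspan \cite{Gr2} found by a modal computation that inertial modes do not force the geostrophic flow at leading order. To our knowledge, however, the theory of \cite{BMN1,BMN2} has had no counterpart for perfect or slipping fluids in these containers, and even a lifespan for the Euler equations which is uniform in $\ep$ was not known. There are two obstacles. First, the Coriolis term does not drop out of the usual Sobolev estimates, where it carries the factor $1/\ep$. Second, the frequencies are roots of polynomials of growing degree and there is no lattice of wave vectors, so resonances cannot be counted as in \cite{BMN2}.

\medbreak
Our starting point is the compensated compactness method, in the form used by Del Santo, Fanelli, Sbaiz and Wr\'oblewska-Kami\'nska \cite{DFSW} for the Navier-Stokes-Fourier system in a slab, after \cite{LM,GSR}. It has two steps. One extracts from the wave system a quantity whose evolution contains no singular term. One then shows that the action of the waves on that quantity is a derivative with respect to the fast time, hence negligible.

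In \cite{DFSW} this identifies a weak limit. We use it to control strong solutions. The slow quantities are now the geostrophic part of the flow and a scale of norms built on the Legendre operator of the ellipsoid. That this operator commutes with the wave operator was observed by Colin de Verdi\`ere and Vidal \cite{CV}; we show that it is also compatible with transport and with slip conditions. The second step gives Greenspan's cancellation, which freezes the geostrophic flow of a perfect fluid.

What remains is the action of waves on waves, and this we treat by arithmetic. In a spheroid of transcendental aspect ratio, a reduction to the flat limit shows that three non-zero frequencies never sum to zero. In the ball they can, and the role of the flat limit is played by the prime $2$. All roots of each dispersion relation, except possibly one, are congruent to $1$ modulo $2$. We prove that the remaining roots have finite multiplicity, and that those which govern the resonances belong to modes trapped near the equator. As a result, the viscous resonant system obeys the estimates of a two-dimensional fluid.

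For Legendre polynomials, the congruence is due to Wahab \cite{Wa} and finite multiplicity to Kadets and Mangoubi \cite{KM}. Our proof of finite multiplicity compares the real and $p$-adic sizes of one algebraic number. A comparison of this kind, for resultants, underlies the irreducibility theorems of Deng \cite{De} and Nguyen-Dang \cite{ND}. Those theorems concern Jacobi polynomials whose parameters are fixed, or equal and small compared with the degree. We need all degrees and parameters at once, and we do not use them.

\medbreak
The paper is organised as follows. Section \ref{s:set} contains the setting and the statements. In Section \ref{s:sing} we prove the uniform bounds and the cancellation. Section \ref{s:res} deals with the resonances. Sections \ref{s:euler} and \ref{s:ns} complete the proofs for perfect and viscous fluids respectively. An estimate on equatorial modes is postponed to the appendix.

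\paragraph*{Notation and conventions.}
We write $\B$ for the unit ball, $x=(x^h,x_3)$, $r=|x|$, $\rho=|x^h|$, and $\theta$ for the azimuthal angle. The norm and the Hermitian product of $L^2(\Omega)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Solutions are real; spaces are complexified when we expand in modes. Constants $c,C>0$ never depend on $\ep$.

\section{Setting of the problem and main results}\label{s:set}

\subsection{Formulation of the problem}

\subsubsection{Primitive system}
Let $\Omega=\mathsf M\B$, with $\mathsf M$ symmetric and positive definite. ``Almost every ellipsoid'' refers to Lebesgue measure on these matrices. Let $H$ be the space of divergence-free $L^2$ fields tangent to $\partial\Omega$, and $\mathbb P$ the orthogonal projector onto $H$. We set
\[
V=H\cap H^1(\Omega),\qquad X^\infty=H\cap C^\infty(\overline\Omega),\qquad b(u,v,w)=\int_\Omega(u\cdot\nabla v)\cdot w .
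\]
Recall that $b(u,v,w)=-b(u,w,v)$ on $V$. If $\nu=0$, we take $\uin\in X^\infty$ and call $T_\ep$ the lifespan of the smooth solution $u_\ep$ of \eqref{eq:main}.

If $\nu>0$, we fix $\gamma\ge0$ and impose Navier's condition
\begin{equation}\label{eq:slip}
2(\mathbb Du\,{\bf n})_{\rm tan}+\gamma u=0\quad\text{on }\partial\Omega,\qquad \mathbb Du=\tfrac12(\nabla u+\nabla u^T).
\end{equation}
Complete slip corresponds to $\gamma=0$. The associated form is $\mc D(u,v)=2\int_\Omega\mathbb Du:\mathbb D\bar v+\gamma\int_{\partial\Omega}u\cdot\bar v$, and Korn's inequality reads $\|u\|_{H^1}^2\le C(\mc D(u,u)+\|u\|^2)$. At fixed $\ep$ the classical theory applies (see \cite{CF}, and \cite{AACG} for the Stokes problem with \eqref{eq:slip}). For $\uin\in H$ there is a global, weakly continuous Leray solution, with
\begin{equation}\label{eq:energy}
\|u_\ep(t)\|^2+2\nu\int_0^t\mc D(u_\ep,u_\ep)\le\|\uin\|^2\qquad\text{for all }t\ge0 .
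\end{equation}
For $\uin\in V$, it coincides with the unique strong solution on a maximal interval $[0,T_\ep[$. On that interval it is continuous in $V$, smooth up to the boundary for $t>0$, and \eqref{eq:energy} is an equality. If $T_\ep<\infty$, its $H^1$ norm blows up at $T_\ep$.

\subsubsection{Inertial modes}
The operator $Lu=\mathbb P(e_3\times u)$ is bounded and skew-adjoint on $H$. Put $S_\tau=e^{-\tau L}$. A real number $\la$ is a \emph{frequency} if $E_\la=\ker(L+i\la)\neq\{0\}$. We write $u_\la=\Pi_\la u$ for the orthogonal projection on $E_\la$. The set of frequencies is symmetric about $0$.

Since ${\rm curl}(e_3\times u)=-\partial_3u$, the space of \emph{geostrophic} fields is $E_0=\{u\in H:\partial_3u=0\}$. In the ball these are the fields $g(\rho)e_\theta$. In a general ellipsoid they are the images of those fields under a linear map which sends $\B$ to $\Omega$ and preserves the direction $e_3$.

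Let $\mc O_d$ be the space of polynomials of degree at most $d$ which are orthogonal in $L^2(\Omega)$ to all polynomials of degree less than $d$, and let $H_d=H\cap\mc O_d^3$. We use the following known facts: see \cite{BR,CV} for (a), and \cite{Br}, \cite[\S2.12]{Gr}, \cite{IJW,BR} for (b).

\begin{proposition}\label{p:modes}
{\rm(a)} In every ellipsoid, $H$ is the orthogonal sum of the spaces $H_d$, $d\ge1$, and $L$ preserves each of them.

{\rm(b)} Let $\Omega$ be the spheroid $\{\rho^2+x_3^2/a^2<1\}$ and let $n\ge2$. Then $H_{n-1}$ has an orthonormal basis of \emph{modes} $\varphi\in E_\la$ whose cylindrical components are proportional to $e^{im\theta}$, with $|m|\le n-1$. For each $m$ there is one mode for each root $\la\in\,]-1,1[$ of
\begin{equation}\label{eq:disp}
(1-X^2)\,(P_n^{|m|})'(X)=m\varkappa\,P_n^{|m|}(X),\qquad X=\varkappa\la,\quad \varkappa=\frac a{\sqrt{1-\la^2+a^2\la^2}} ,
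\end{equation}
where $P_n^{|m|}$ is the associated Legendre function.
\end{proposition}

Modes are labelled by $(n,m,\la)$, and we always write
\[
k=n-|m|\ge1 .
\]
Complex conjugation changes $(m,\la)$ into $(-m,-\la)$.

\subsubsection{The resonant system}
For fields with finitely many frequencies, each component being in $V$, define
\begin{equation}\label{eq:bres}
\br(u,v,w)=\sum_{\la_1+\la_2+\la_3=0}b(u_{\la_1},v_{\la_2},w_{\la_3})=\lim_{T\to\infty}\frac1T\int_0^Tb(S_\tau u,S_\tau v,S_\tau w)\,d\tau
\end{equation}
and $\mc D_{\rm res}(u,v)=\sum_\la\mc D(u_\la,v_\la)$. These forms will be extended by continuity. The filtering method of Schochet \cite{Sc} suggests that $u_\ep\approx S_{t/\ep}U$, where
\begin{equation}\label{eq:lim}
\frac d{dt}\langle U,\psi\rangle+\br(U,U,\bar\psi)+\nu\,\mc D_{\rm res}(U,\psi)=0,\qquad U(0)=\uin .
\end{equation}
If $\nu=0$, both $U(t)$ and the test fields $\psi$ belong to $X^\infty$. If $\nu>0$, we take $\psi\in\mc V$ and $U\in L^\infty_{\rm loc}([0,\infty[;H)\cap L^2_{\rm loc}([0,\infty[;\mc V)$, where
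\[
\mc V=\Big\{u\in H:\ \|u\|_{\mc V}^2:=\sum_\la\|u_\la\|_{H^1}^2<\infty\Big\}.
\]

\subsection{Main results}

The first two statements concern perfect fluids.

\begin{theorem}\label{t:conv}
Let $\nu=0$, let $\Omega$ be any ellipsoid and let $\uin\in X^\infty$. Then $T_\ep\ge c(\Omega)/\|\uin\|_{H^7}$ for all $\ep>0$. System \eqref{eq:lim} has a unique maximal smooth solution $U$, defined on an interval $[0,T_{\rm res}[$, and $\liminf_{\ep\to0}T_\ep\ge T_{\rm res}$. For all $T<T_{\rm res}$ and $j\in\mathbb N$,
\[
u_\ep-S_{t/\ep}U\longrightarrow0\qquad\text{in }C\big([0,T];C^j(\overline\Omega)\big).
\]
Moreover $\Pi_0U(t)=\Pi_0\uin$, and $u_\ep$ converges to this steady field weakly-$*$ in $L^\infty(0,T;H)$.
\end{theorem}

\begin{theorem}\label{t:life}
Let $\nu=0$. One has $T_{\rm res}=\infty$, hence $T_\ep\to\infty$ as $\ep\to0$, in the following cases.
\begin{itemize}
\item[\rm(a)] For every $\uin\in X^\infty$, if $\Omega$ lies outside a set of ellipsoids of measure zero. Every spheroid $\{\rho^2+x_3^2/a^2<1\}$ with $a$ transcendental lies outside that set.
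\item[\rm(b)] For every $\uin$ in a dense $G_\delta$ subset of $X^\infty$, if $\Omega=\B$. This subset contains all polynomial fields and all axisymmetric fields of $X^\infty$, with or without swirl.
\end{itemize}
\end{theorem}

For viscous fluids in the ball, no restriction on the data is needed.

\begin{theorem}\label{t:ns}
Let $\Omega=\B$, $\nu>0$ and $\gamma\ge0$. For every $R>0$ there is $\ep_0=\ep_0(R,\nu,\gamma)>0$ such that, if $\uin\in V$, $\|\uin\|_{H^1}\le R$ and $\ep\le\ep_0$, the solution of \eqref{eq:main}, \eqref{eq:slip} is smooth for all $t>0$.

In addition, \eqref{eq:lim} has a unique global solution $U$, and $u_\ep-S_{t/\ep}U\to0$ in $C([0,T];H)$ for all $T>0$.
\end{theorem}

\begin{remark}
{\rm In the ball, with $\nu=0$ or $\gamma=0$, a change of frame turns \eqref{eq:main} into the usual equations without Coriolis force, with datum $\frac1{2\ep}e_3\times x+\uin$. Thus the Navier-Stokes equations in a stress-free ball are globally regular once a large enough rigid rotation is added to the datum. Likewise, for $\uin$ as in Theorem \ref{t:life}(b), the Euler flow issued from $e_3\times x+\delta\uin$ lives for a time $T_\delta$ with $\delta T_\delta\to\infty$ as $\delta\to0$.}
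\end{remark}

These theorems depend on a description of the \emph{resonant triples}, that is, triples of frequencies with $\la_1+\la_2+\la_3=0$. In the ball the frequencies are algebraic numbers. Fix an extension $|\cdot|_2$ of the $2$-adic absolute value to $\overline\Q$. We say that $\la$ is \emph{odd} if $|\la'-1|_2<1$ for all conjugates $\la'$ of $\la$. A frequency which is neither zero nor odd is \emph{exceptional}. Both notions are invariant under $\la\mapsto-\la$. We set
\[
\Sigma_1=\{\text{rational frequencies with }|\la|_2<1\}\ni0,\qquad
\Sigma_2=\{\text{exceptional frequencies with }[\Q(\la):\Q]\le4\}.
\]

\begin{theorem}\label{t:res}
{\rm(a)} In almost every ellipsoid, and in the spheroids of Theorem \ref{t:life}{\rm(a)}, every resonant triple contains $0$.

{\rm(b)} In the ball the following properties hold.
\begin{itemize}
\item[\rm(i)] Every resonant triple has a member in $\Sigma_1$ or two members in $\Sigma_2$. No mode with $m=0$ has an exceptional frequency.
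\item[\rm(ii)] If $\la$ is exceptional, then $\dim E_\la<\infty$.
\item[\rm(iii)] There is $C_0$ such that $k\le C_0\log n$ for all modes with frequency in $\Sigma_2$.
\item[\rm(iv)] The sum of $n^{-2/5}$ over all modes with frequency in $\Sigma_1\setminus\{0\}$ is finite.
\end{itemize}
\end{theorem}

\begin{remark}
{\rm The conclusion of (a) fails in the ball: $1/n$ is a frequency for each $n\ge2$, and $\frac12=\frac13+\frac16$. We do not know whether Theorem \ref{t:life}(b) holds for \emph{all} smooth data. Our arguments give no rate for $T_\ep$ and no explicit value of $\ep_0$.}
\end{remark}

\section{Analysis of the singular perturbation}\label{s:sing}

In this section we identify the quantities which are insensitive to the Coriolis force and study their evolution.

\subsection{Uniform bounds}

\subsubsection{Preliminaries}
On $\B$, let $A=I-x\otimes x$ and
\[
\mc L=-\dv(A\nabla)=-\Delta+(x\cdot\nabla)^2+3\,x\cdot\nabla,\qquad |Zf|^2:=A\nabla f\cdot\nabla\bar f=(1-r^2)|\nabla f|^2+|x\times\nabla f|^2 .
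\]
Both act on vector fields componentwise. Since $Ax=0$ on $\partial\B$, the Legendre operator $\mc L$ is symmetric on $C^\infty(\overline\B)$, and $\langle\mc Lf,f\rangle=\|Zf\|^2$. It acts on $\mc O_d$ as the scalar $d(d+3)$.

The projection of the sphere $\mathbb S^4$ on its first three coordinates sends the surface measure to a multiple of Lebesgue measure on $\B$, and it turns $\mc L$ into $-\Delta_{\mathbb S^4}$. The Sobolev and Bernstein inequalities on $\mathbb S^4$, and Markov's inequality on $\B$, therefore give
\begin{gather}
\|f\|_{L^4}\le C(\|f\|+\|Zf\|),\label{eq:sob}\\
\|f\|_{W^{1,\infty}}\le Cd^4\|f\|,\qquad\|Zf\|\le Cd\,\|f\|\qquad\text{for }f\in\mc O_d,\ d\ge1.\label{eq:bern}
\end{gather}
These facts pass to any ellipsoid by a linear change of variables.

Let $u^{(d)}$ be the component of $u\in H$ in $H_d$. Set $\mc Nu=\sum_dd\,u^{(d)}$ and $\|u\|_s=\|\mc N^su\|$, and let $X^s$ be the corresponding space. The embeddings $X^s\subset X^{s'}$, $s>s'$, are compact. For integer $s$ one has $\|u\|_s\le C\|u\|_{H^s}$, and by \eqref{eq:bern} the norms $\|\cdot\|_s$ define the $C^\infty$ topology of $X^\infty$. By Proposition \ref{p:modes}(a), $L$ commutes with $\mc N$. Hence \emph{$S_\tau$ is unitary on every $X^s$}.

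\subsubsection{The inviscid case}

\begin{lemma}\label{l:tame}
In any ellipsoid, for $s\ge1$ and $u,v,w\in X^\infty$,
\begin{gather}
|b(u,v,\mc N^{2s}v)|\le C_s\big(\|u\|_7\|v\|_s+\|v\|_7\|u\|_s\big)\|v\|_s,\label{eq:tame}\\
|b(u,v,\mc N^{2s}w)|\le C_s\|u\|_s\|v\|_{s+6}\|w\|_s,\qquad|b(u,v,w)|\le C\|u\|\,\|v\|\,\|w\|_5 .\label{eq:crude}
\end{gather}
The form $\br$ extends to $X^\infty$ and satisfies the same bounds.
\end{lemma}

\begin{proof}
Let $b_{ijl}=b(u^{(i)},v^{(j)},w^{(l)})$ and $\pi_{ijl}=\|u^{(i)}\|\|v^{(j)}\|\|w^{(l)}\|$. Each factor is orthogonal to all polynomials of lower degree. Using also the antisymmetry of $b$, we see that $b_{ijl}=0$ unless each index is at most the sum of the other two. By \eqref{eq:bern} and antisymmetry,
\begin{equation}\label{eq:b1}
|b_{ijl}|\le C\min(j,l)^4\,\pi_{ijl}.
\end{equation}
On the ball we have $|u\cdot\nabla f|^2\le(A^{-1}u\cdot\bar u)|Zf|^2$, and $A^{-1}u\cdot\bar u=|u|^2+|u\cdot x|^2/(1-r^2)$ is at most $C\|u\|_{W^{1,\infty}}^2$ when $u$ is tangent to the boundary. Hence, in any ellipsoid,
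\begin{equation}\label{eq:b2}
|b_{ijl}|\le C\,i^4j\,\pi_{ijl}.
\end{equation}

When $w=v$, antisymmetry gives $b(u,v,\mc N^{2s}v)=\frac12\sum(l^{2s}-j^{2s})b_{ijl}$, with a summand which is symmetric in $(j,l)$. If $i$ is the smallest index, then $j\asymp l$ and $|j-l|\le i$, so the summand is at most $C_si^5(jl)^s\pi_{ijl}$ by \eqref{eq:b2}. By the Cauchy-Schwarz inequality these terms add up to at most $C_s\sum_ii^6\|u^{(i)}\|\,\|v\|_s^2$. If $j$ is the smallest index, then $i\asymp l$ and $|i-l|\le j$, and the summand is at most $C_sj^4(il)^s\pi_{ijl}$ by \eqref{eq:b1}. These terms add up to at most $C_s\sum_jj^5\|v^{(j)}\|\,\|u\|_s\|v\|_s$. This proves \eqref{eq:tame}.

The first bound in \eqref{eq:crude} follows in the same way from \eqref{eq:b1}, $l\le2ij$ and $|i-l|\le j$. The second follows from $\|\nabla w\|_{L^\infty}\le C\|w\|_5$. The bounds pass to $\br$ by \eqref{eq:bres} and the density of polynomial fields.
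\end{proof}

\subsubsection{The viscous case}
The norm $\|\cdot\|_1$ controls only tangential derivatives at the wall. That such norms suit Navier's condition is familiar from the inviscid limit \cite{MR}. Here they give a blow-up criterion which does not involve $\ep$.

\begin{proposition}\label{p:blow}
Let $\Omega=\B$, $\nu>0$, $\uin\in V$, and suppose $T_\ep<\infty$. Set $\Phi(t)=\int_t^{T_\ep}(1+\|u_\ep\|_{H^1}^2)$. Then, with $c=c(\nu,\gamma)>0$,
\[
\Phi(0)\ge\frac c{1+\|\uin\|_{H^1}^2},\qquad\Phi(t)\ge c\,\sqrt{T_\ep-t}\quad\text{for }0\le t<T_\ep .
\]
\end{proposition}

\begin{proof}
Write $u=u_\ep$, $y=\|u\|^2+\|Zu\|^2$ and $K=\|Z\nabla u\|+\|u\|_{H^1}$. For $0<t<T_\ep$ the field $\mc Lu=\mc N(\mc N+3)u$ belongs to $X^\infty$. When we test the equation against it, the pressure and the Coriolis force disappear.

\emph{The viscous term.} We have $\nabla\mc Lu=(\mc L+2\,x\cdot\nabla+4)\nabla u$. Integrating by parts,
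\[
-\langle\Delta u,\mc Lu\rangle=\|Z\nabla u\|^2+\|\nabla u\|^2+\int_{\partial\B}\big(|\nabla u|^2-\partial_ru\cdot\mc Lu\big).
\]
On $\partial\B$, condition \eqref{eq:slip} reads $(\partial_ru)_{\rm tan}=(1-\gamma)u$, and the field $\mc Lu=-\Delta_{\mathbb S^2}u+2\partial_ru$ is tangent. The boundary integral thus equals
\[
\int_{\partial\B}\big(|\partial_ru|^2+\gamma|\nabla_{\mathbb S^2}u|^2-2(1-\gamma)^2|u|^2\big).
\]
By the trace theorem, $-\langle\Delta u,\mc Lu\rangle\ge\frac12K^2-C\|u\|_{H^1}^2$.

\emph{The convective term.} Let $\Xi=(u,\ x\times\nabla u,\ \sqrt{1-r^2}\,\nabla u)$, so that $\|\Xi\|^2=y$, and let $\phi=u\cdot x$. Integration by parts gives
\[
b(u,u,\mc Lu)=\int_\B\sum_{i,j}A_{ij}(\partial_iu\cdot\nabla u)\cdot\partial_ju+\int_\B(u\cdot\nabla u)\cdot(x\cdot\nabla u).
\]
Since $u=Au+\phi x$, we obtain
\begin{equation}\label{eq:nl}
|b(u,u,\mc Lu)|\le C\int_\B|\Xi|\,\Big(|\Xi|+\frac{|\phi|}{1-r}\Big)\,|\nabla u| .
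\end{equation}
The region $r<1/2$ contributes at most $C\|\Xi\|^3_{L^3(r<1/2)}\le Cy^{3/4}K^{3/2}$.

In the shell $r>1/2$ we use the norms $L^p_rL^q_\omega$, with $\omega\in\mathbb S^2$. Ladyzhenskaya's inequality on $\mathbb S^2$ gives
\[
\|\Xi\|_{L^2_rL^4_\omega}^2\le Cy^{1/2}K,\qquad\|\nabla u\|^2_{L^2_rL^4_\omega}\le C\|u\|_{H^1}K .
\]
Because $\dv u=0$, we have $x\cdot\nabla\phi=\phi-\sum A_{ij}\partial_ju_i$, so $|\partial_r\phi|\le C|\Xi|$ in the shell. As $\phi$ vanishes on $\partial\B$, Hardy's inequality bounds $\phi/(1-r)$ by $C\,\Xi$ in $L^2_rL^4_\omega$. Next, the identity
\[
2\|F\|^2=\int_\B(1-r^2)\big(5|F|^2+2F\cdot(x\cdot\nabla F)\big),
\]
applied to $F=\nabla u$, shows that $\|\nabla u\|^2\le Cy^{1/2}K$. Therefore
\[
\|\Xi\|^2_{L^\infty_rL^2_\omega}\le Cy+C\int_{r>1/2}\big|\partial_r|\Xi|^2\big|\le C\big(y^{1/2}K+\|\nabla u\|^2\big)\le Cy^{1/2}K .
\]
Altogether, \eqref{eq:nl} is bounded by $Cy^{1/2}\|u\|_{H^1}^{1/2}K^{3/2}$. Young's inequality yields
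\begin{equation}\label{eq:y}
y'\le C(1+y)^2\|u\|_{H^1}^2 .
\end{equation}

\emph{Conclusion.} If $y$ were bounded on $[0,T_\ep[$, then so would be $\|u\|_{L^4}$, by \eqref{eq:sob}. The usual $H^1$ estimate at fixed $\ep$, with $\|u\cdot\nabla u\|\le C\|u\|_{L^4}\|u\|_{H^1}^{1/4}\|u\|_{H^2}^{3/4}$, would then exclude blow-up. So $y$ is unbounded, and integrating \eqref{eq:y} gives $(1+y(t))^{-1}\le C\Phi(t)$. At $t=0$ this is the first claim. Since $1+y\le-\Phi'$, we also get $-\Phi\Phi'\ge c$, which gives the second.
\end{proof}

\subsection{A constraint on the limit}

The next statement is Greenspan's cancellation \cite{Gr2}. We prove it by the method used for the oscillating part of the convective term in \cite{DFSW}: the wave system turns that term into a time derivative.

\begin{proposition}\label{p:cancel}
In any ellipsoid, $\br(U,U,G)=0$ for all $U\in X^\infty$ and $G\in E_0\cap X^\infty$.
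\end{proposition}

\begin{proof}
By density we may assume that $U$ is a polynomial. For $\eta\in X^\infty$, the bracket $[G,\eta]=G\cdot\nabla\eta-\eta\cdot\nabla G$ belongs to $X^\infty$, and $b(\eta,\eta,G)=\int\eta\cdot[G,\eta]$.

Write $S_\tau U=U_0+\widetilde u(\tau)$. The terms which are linear in $\widetilde u$ have zero mean in $\tau$. Moreover $[G,U_0]=0$, because the fields $g(\rho)e_\theta$ commute and linear maps preserve brackets. It remains to treat $b(\widetilde u,\widetilde u,G)$.

The field $\xi=\sum_{\la\ne0}(i\la)^{-1}e^{i\la\tau}U_\la$ satisfies $\widetilde u=\partial_\tau\xi=-\mathbb P(e_3\times\xi)$. Hence
\[
b(\widetilde u,\widetilde u,G)=-\sigma(\xi,\partial_\tau\xi),\qquad\sigma(\xi,\eta):=\int_\Omega(e_3\times\xi)\cdot[G,\eta]=\int_\Omega\det\big(\xi^h,[G,\eta]^h\big).
\]
Since $\partial_3G=0$ and the matrix $\nabla_hG^h$ is trace-free,
\[
\det([G,\xi]^h,\eta^h)+\det(\xi^h,[G,\eta]^h)=G\cdot\nabla\det(\xi^h,\eta^h).
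\]
Integrating over $\Omega$, we find that $\sigma$ is symmetric. So $b(\widetilde u,\widetilde u,G)=-\frac12\partial_\tau\sigma(\xi,\xi)$ is the derivative of a bounded function, and its mean vanishes.
\end{proof}

\section{Analysis of the resonances}\label{s:res}

This section is devoted to the proof of Theorem \ref{t:res}. For $0\le k\le n$, let $G_{n,k}$ be the monic multiple of the derivative of order $n-k$ of the Legendre polynomial $P_n$:
\begin{equation}\label{eq:G}
G_{n,k}(x)=\sum_{0\le j\le k/2}(-1)^j\binom k{2j}\frac{1\cdot3\cdots(2j-1)}{(2n-1)(2n-3)\cdots(2n-2j+1)}\,x^{k-2j}.
\end{equation}
Its roots are simple and lie in $]-1,1[$, and $G_{n,k}'=kG_{n,k-1}$. For $m\ge0$ and $G=G_{n,k}$, relation \eqref{eq:disp} becomes
\begin{equation}\label{eq:disp2}
(1-X^2)\,G'(X)=m(\varkappa+X)\,G(X).
\end{equation}

\subsection{The case of generic ellipsoids}

\begin{proof}[Proof of Theorem \ref{t:res}{\rm(a)}]
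Consider a spheroid with $B=a^2$ transcendental. Let $\la\ne0$ be the frequency of a mode with $m\ge0$, and put $\xi=X^2\in\,]0,1[$. Then $\xi\in\Q(B,\la)$ and
\begin{equation}\label{eq:xi}
\xi(1-\la^2)=B\la^2(1-\xi).
\end{equation}
We shall see that $\la$ is algebraic over $\Q(B)$. Fix a place of the algebraic closure of $\Q(B)$ above $B=0$. We claim that each conjugate of $\la$ reduces there either to $\pm1$ or to a rational number $e$ with $0<|e|<1$, and that the second case occurs for at most half of the conjugates.

If $m=0$, then $\xi\in\overline\Q$ by \eqref{eq:disp2}. Every conjugate of $\la^2=\xi/(\xi+B(1-\xi))$ then reduces to $1$.

If $m\ge1$, then $G(X)\neq0$, because the roots of $G$ are simple. The quantity $\psi=XG'(X)/(mG(X))$ is a rational function of $\xi$ with rational coefficients. Relations \eqref{eq:disp2} and \eqref{eq:xi} give
\[
\la=\frac\xi{(1-\xi)\psi-\xi},\qquad B=\mc R(\xi):=\frac{\psi\,\big((1-\xi)\psi-2\xi\big)}\xi .
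\]
So $\xi$ is transcendental, and its degree over $\Q(B)$ is $\deg\mc R$. Its conjugates reduce to the zeros of $\mc R$, counted with multiplicity. Since $\psi(\infty)=k/m$, the point $\infty$ is not a zero. At a zero $\xi_0\ne0$, either $\psi=0$ and $\la=-1$, or $(1-\xi)\psi=2\xi$ and $\la=1$.

It remains to examine $\xi_0=0$. If $k$ is odd, then $\psi(0)=1/m$ and $0$ is a pole of $\mc R$. If $k$ is even, then $\psi=-c_1\xi+O(\xi^2)$ with $c_1$ a positive rational, by \eqref{eq:G}. In that case $0$ is a simple zero of $\mc R$, at which $\la=-1/(c_1+1)$. Moreover $\deg\mc R\ge2$, since the zeros of $G$ give double poles. The claim follows, and it extends to $m<0$ by symmetry.

Now suppose that three non-zero frequencies sum to zero. Apply an element of the Galois group of their normal closure over $\Q(B)$, and reduce. Since $\pm1\pm1\pm1\ne0$ and $\pm1\pm1+e\ne0$, at least two of the three residues differ from $\pm1$. But by the claim, the average number of such residues over the group is at most $3/2$. This is a contradiction.

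For a general ellipsoid, the matrix $\mathsf M$ identifies $\bigoplus_{j\le d}H_j$ with the corresponding space for the ball. On this space $L$ is given by a matrix which is analytic in $\mathsf M$. By the description of $E_0$, the dimension of its kernel does not depend on $\mathsf M$. So the product of $\la_1+\la_2+\la_3$ over all triples of its non-zero frequencies, counted with multiplicity, is an analytic function of $\mathsf M$. It does not vanish at the spheroids above, hence its zero set has measure zero. We conclude by taking the union over $d$.
\end{proof}

\subsection{The case of the ball: parity}

From now on in this section, $\Omega=\B$, so that $\varkappa=1$ and $X=\la$. For $m=0$ the frequencies are the roots of $G_{n,n-1}$. For $m\ge1$ they are the roots of
\[
F_{n,k}(x)=k(1-x)\,G_{n,k-1}(x)-m\,G_{n,k}(x).
\]
Put $\alpha=(1+x)/2$ and $\beta=(1-x)/2$. The polynomial $G_{n,k}$ is proportional to ${}_2F_1(-k,n+m+1;m+1;\beta)$, and $F_{n,k}=-(\beta\partial_\beta+m)G_{n,k}$. Hence $F_{n,k}$ is proportional to
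\begin{equation}\label{eq:hyp}
{}_2F_1(-k,n+m+1;m;\beta)=\sum_{j=0}^k\binom kj\frac{(n+m+1)_j}{(m)_j}\,(-\beta)^j ,
\end{equation}
that is, to the Jacobi polynomial $P_k^{(m-1,m+1)}$. Its $k$ roots are simple and lie in $]-1,1[$. In particular, \emph{all conjugates of a frequency lie in $]-1,1[$}. We also recall from \cite[(4.3.2)]{Sz} that, with $[z^k]$ denoting the coefficient of $z^k$,
\begin{equation}\label{eq:gen}
P_k^{(\mu,\mu')}(x)=[z^k]\,(1+\alpha z)^{k+\mu}(1-\beta z)^{k+\mu'} .
\end{equation}

\begin{lemma}\label{l:par}
The non-zero roots of every $G_{n,k}$ are odd. Every frequency has at most one conjugate $\la'$ with $|\la'-1|_2\ge1$.
\end{lemma}

\begin{proof}
The fractions in \eqref{eq:G} are quotients of odd integers, and $\binom k{2j}\equiv\binom{\lfloor k/2\rfloor}j$ modulo $2$. So $G_{n,k}$ is congruent to $(x+1)^k$ for even $k$, and to $x(x+1)^{k-1}$ for odd $k$. In the second case $0$ is a root. This gives the first assertion, and also the second one for $m=0$.

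For $m\ge1$, let $g=\gcd(k,m)$, $k'=k/g$ and $m'=m/g$. Modulo $2$,
\begin{equation}\label{eq:mod2}
\frac{F_{n,k}}g\equiv(x+1)^{k-1}\times\begin{cases}k'(x+1)+m'x&\text{if $k$ is odd},\\ k'x+m'(x+1)&\text{if $k$ is even}.\end{cases}
\end{equation}
The last factor is not zero, because $k'$ and $m'$ are not both even. Hence at least $k-1$ of the $k$ roots satisfy $|x-1|_2<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:res}{\rm(b)(i)}]
The assertion on $m=0$ is contained in the lemma. Let $\la_1+\la_2+\la_3=0$. Since $0\in\Sigma_1$, we may assume that no $\la_i$ vanishes. In the Galois group of the normal closure, let $\mc A_i=\{\sigma:|\sigma\la_i-1|_2\ge1\}$. By the lemma, the density $\delta_i$ of $\mc A_i$ is $0$ if $\la_i$ is odd, and $1/[\Q(\la_i):\Q]$ if $\la_i$ is exceptional. Three numbers congruent to $1$ cannot sum to zero, so the sets $\mc A_i$ cover the group. We order them so that $\delta_1\ge\delta_2\ge\delta_3$.

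If $\delta_1\le1/2$, then $\delta_2\ge1/4$, and $\la_1,\la_2\in\Sigma_2$. Otherwise $\la_1$ is rational and $|\la_1|_2\ne1$. If $|\la_1|_2<1$, then $\la_1\in\Sigma_1$. If $|\la_1|_2>1$, then $\mc A_2$ and $\mc A_3$ already cover the group, so $\delta_2\ge1/2$ and again $\la_1,\la_2\in\Sigma_2$.
\end{proof}

\subsection{The exceptional frequencies}

We turn to (ii) and (iii). By symmetry it is enough to consider $m\ge1$. Let $\la\neq0$ be a root of $F_{n,k}$, and let $\alpha,\beta$ be evaluated at $x=\la$.

For a place $w$ of $\Q(\la)$, let $|\cdot|_w$ extend the usual or the $p$-adic absolute value, and let $\omega_w$ be the local degree divided by $[\Q(\la):\Q]$. The weights above each place of $\Q$ sum to $1$. We use the product formula $\sum_w\omega_w\log|\cdot|_w=0$, and Northcott's theorem that only finitely many algebraic numbers have bounded degree and height (see \cite{BG}). Since $\alpha+\beta=1$ and all conjugates of $\alpha$ and $\beta$ lie in $]0,1[$, these two numbers have the same logarithmic height
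\[
h=\sum_{w\nmid\infty}\omega_w\log^+|\alpha|_w .
\]
It is also the height of $1/\alpha$ and of $1/\beta$. A finite place is \emph{good} if $|\alpha|_w=|\beta|_w=1$, and \emph{bad} otherwise.

\subsubsection{An auxiliary number}
Let
\[
Q=(1+\alpha z)(1-\beta z),\qquad f=(1+\alpha z)^{n-1}(1-\beta z)^{n+1}=\sum_jf_jz^j .
\]
By \eqref{eq:gen}, $f_k=0$. The equation $Qf'=(n\la-1-2n\alpha\beta z)f$ gives
\begin{equation}\label{eq:rec}
(j+1)f_{j+1}=\big((n-j)\la-1\big)f_j-\alpha\beta\,(2n-j+1)f_{j-1}.
\end{equation}
Thus $f_{k-1}\ne0$, since otherwise $f_0$ would vanish. We define
\[
I=\frac1{\alpha\beta(2n-k+1)f_{k-1}},\qquad\Theta=\sum_{j<k}f_jz^j,\qquad Y=I\,\Theta .
\]
From \eqref{eq:rec} and $f_k=0$ we get
\begin{equation}\label{eq:Y}
Qf\,(Y/f)'=z^k,\qquad\deg Y<k,\qquad Y(0)=I .
\end{equation}
Finally, set $\kappa=k/n$, $\ell=\lceil k/2\rceil$ and $\Lambda={\rm lcm}(n-\ell,\dots,n,n+1)$.

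\begin{lemma}\label{l:I}
{\rm(a)} At a real place, where $\alpha,\beta$ take the values $\alpha_w,\beta_w$,
\[
|I|_w\le\frac\pi{2\beta_w}\,\Psi_w(\kappa)^n,\qquad\Psi_w(\kappa):=\sup_{y>0}\frac{y^\kappa}{\sqrt{(1+\alpha_w^2y^2)(1+\beta_w^2y^2)}} .
\]
{\rm(b)} At every finite place, $|I|_w\le2n\max(1,|\alpha|_w)^{-k}$.

\noindent{\rm(c)} At a good place above $p$, $|I|_w\le|\Lambda|_p^{-1}$.
\end{lemma}

\begin{proof}
(a) Integrate $(Y/f)'=z^k/(Qf)$ from $0$ to $i\infty$, and use $\int_0^\infty(1+\beta_w^2y^2)^{-1}dy=\pi/(2\beta_w)$.

(b) Let $\mathfrak o$ be the ring of integers at $w\mid p$. Suppose first that $|\alpha|_w=1$. In the variable $\zeta=1+\alpha z$ we have $1-\beta z=(1-\beta\zeta)/\alpha$. By \eqref{eq:Y}, the series $W=Y(1-\beta\zeta)^{-n-1}$ satisfies
\[
\zeta\,\partial_\zeta W-(n-1)W=z^k(1-\beta\zeta)^{-n-2}\in\mathfrak o[[\zeta]].
\]
Since $1-\beta\zeta$ is a unit of $\mathfrak o[[\zeta]]$, it follows that
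\begin{equation}\label{eq:jet}
\big|[\zeta^j]Y\big|_w\le\max_{0\le i\le j}|n-1-i|_p^{-1}\qquad\text{for }j<k .
\end{equation}
If $|\beta|_w=1$, the same argument in the variable $\zeta'=1-\beta z$ gives \eqref{eq:jet} with $n+1$ in place of $n-1$. In both cases $I$ is the sum of these coefficients, so $|I|_w\le n+1$.

The remaining case is $|\alpha|_w=|\beta|_w>1$. Take now $\zeta=1/(\alpha z)$. Then $\zeta^{2n}f$ and $\zeta^2Q$ are units of $\mathfrak o[[\zeta]]$, so $\partial_\zeta(Y/f)\in\alpha^{-k-1}\mathfrak o[[\zeta]]$. Also $Y/f$ vanishes at $\zeta=0$. The number $I$ is the coefficient of $\zeta^{2n}$ in $(\zeta^{2n}f)(Y/f)$. Integration up to that order only introduces denominators $j\le2n$, whence $|I|_w\le2n|\alpha|_w^{-k-1}$.

(c) By \eqref{eq:jet} and its analogue, $\Lambda Y$ is integral modulo $(1+\alpha z)^\ell$ and modulo $(1-\beta z)^\ell$. These two polynomials have unit leading coefficients. They are comaximal in $\mathfrak o[z]$, because $\beta(1+\alpha z)+\alpha(1-\beta z)=1$. As $\deg Y<2\ell$, the Chinese remainder theorem gives $\Lambda Y\in\mathfrak o[z]$.
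\end{proof}

At a bad place, $|\log|\alpha|_w|+|\log|\beta|_w|\ge(\log2)/[\Q(\la):\Q]$. The weighted sum of the left-hand side over all places is $4h$. So the bad places have total weight at most $Ch$. The product formula for $I$ now yields
\begin{equation}\label{eq:star}
kh\ \le\ n\sum_{w\mid\infty}\omega_w\log\Psi_w(\kappa)+\sum_{w\ {\rm good}}\omega_w\log|I|_w+C(1+h)\log n,
\end{equation}
where $C$ depends only on $[\Q(\la):\Q]$.

\subsubsection{Finite multiplicity}

\begin{proof}[Proof of Theorem \ref{t:res}{\rm(b)(ii)}]
Fix an exceptional $\la$, and suppose that it is a root of $F_{n,k}$ for pairs $(n,k)$ with $n$ arbitrarily large. In this proof constants may depend on $\la$.

\emph{Step 1: $\kappa$ is bounded below.} By \eqref{eq:rec}, the numbers $g_j=j!f_j$ satisfy $g_{j+1}=a_jg_j-b_jg_{j-1}$ for $0\le j<k$, with $|a_j|\ge m|\la|-1$, $b_0=0$ and $0\le b_j\le kn/2$. If $m|\la|-1\ge\sqrt{2kn}$, induction gives $|g_{j+1}|\ge\sqrt{kn/2}\,|g_j|>0$, which contradicts $f_k=0$. So $(n-k)|\la|<1+\sqrt{2kn}$, and $\kappa\ge c>0$.

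\emph{Step 2: the real places.} One has $(1+\alpha^2y^2)(1+\beta^2y^2)=(1+\alpha\beta y^2)^2+\la^2y^2$, and no conjugate of $\la$ is zero. For $\kappa\in[c,1]$, the supremum defining $\Psi_w$ is attained in a fixed compact subset of $]0,\infty[$. Hence there is $\eta>0$ such that
\[
\Psi_w(\kappa)\le e^{-\eta}(\alpha_w\beta_w)^{-\kappa/2}\,\sup_{t>0}\frac{t^{\kappa/2}}{1+t}.
\]
The inequality $\binom njt^j\le(1+t)^n$, for $j=\lfloor k/2\rfloor$ and $j=\ell$, gives $\binom n\ell t^{k/2}\le n(1+t)^n$. Also $-\sum_{w\mid\infty}\omega_w\log(\alpha_w\beta_w)\le2h$. So \eqref{eq:star} becomes
\begin{equation}\label{eq:star2}
\eta n+\log\binom n\ell\le\sum_{w\ {\rm good}}\omega_w\log|I|_w+C\log n .
\end{equation}

\emph{Step 3: the good places.} Let $\delta=\eta/4$ and take $n$ large. By Lemma \ref{l:I}(b) and the prime number theorem, the primes $p\le\delta n$ contribute at most $2\delta n$ to the sum in \eqref{eq:star2}. For $p>\delta n$ we have $p^2>n+1$, so $|I|_w\le p$ by Lemma \ref{l:I}(c). Those among these primes which divide $n(n+1)(k+1)$ contribute $O(\log n)$. We claim that, for the others,
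\begin{equation}\label{eq:claim}
|I|_w>1\quad\Longrightarrow\quad p\ \Big|\ \binom n\ell .
\end{equation}
Granting this, \eqref{eq:star2} gives $\eta n\le\eta n/2+C\log n$, which is false for large $n$.

To prove \eqref{eq:claim}, write $n=n_1p+n_0$ and $k=k_1p+k_0$, with $1\le n_0\le p-2$, $0\le k_0\le p-2$ and $k_1\le n_1\le1/\delta$. By \eqref{eq:gen}, the number $q=[z^{k_1}]Q^{n_1}$ is a non-zero rational multiple of $G_{n_1,k_1}(\la)$. It is not zero, by Lemma \ref{l:par}, \emph{because $\la$ is exceptional}. Only finitely many values of $q$ occur, so $q$ is a unit at $w$ when $n$ is large.

We now compute in the residue field at $w$. There $f=f_*Q^{n_1p}$, where $f_*=(1+\alpha z)^{n_0-1}(1-\beta z)^{n_0+1}$ has degree $2n_0$. If $|I|_w>1$, then \eqref{eq:Y} divided by $I$ shows that $(\Theta/f)'=0$, hence $(\Theta/f_*)'=0$. So $\Theta/f_*$ is a $p$-th power. Its poles have order less than $p$, so it is a polynomial. Since $\Theta\equiv f$ modulo $z^{k+1}$, its coefficient of $z^{k_1p}$ is $q^p\ne0$. Therefore
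\[
k-1\ge\deg\Theta\ge2n_0+k_1p,\qquad\text{that is,}\qquad k_0>2n_0 .
\]
The residue of $\ell$ modulo $p$ is $\lceil k_0/2\rceil$ or $\lceil(p+k_0)/2\rceil$, according to the parity of $k_1$. Both lie in $]n_0,p-1]$. Lucas' theorem gives \eqref{eq:claim}.
\end{proof}

\subsubsection{Frequencies of small degree}

\begin{proof}[Proof of Theorem \ref{t:res}{\rm(b)(iii)}]
Since $\max(\alpha_w,\beta_w)\ge1/2$, we have $\Psi_w(\kappa)\le\sup_yy^\kappa(1+y^2/4)^{-1/2}\le2^\kappa\kappa^{\kappa/2}$.

Let $J=\ell+2$. Each prime power $p^i>J$ which divides one of the $J$ integers defining $\Lambda$ contributes $1$ to the exponent of $p$ in $\binom{n+1}J$, by Legendre's formula. So $\Lambda$ divides $\binom{n+1}J\,{\rm lcm}(1,\dots,J)$, and Chebyshev's bound gives
\[
\log\Lambda\le\frac k2\log\frac nk+Ck+C\log n .
\]
We insert both estimates and Lemma \ref{l:I}(c) in \eqref{eq:star}. The terms in $\log(n/k)$ cancel, and for $\la\in\Sigma_2$ we get
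\[
kh\le C_1k+C_1(1+h)\log n
\]
with an absolute constant $C_1$. If $k\ge2C_1\log n$, then $h\le2C_1+1$. By Northcott's theorem this leaves finitely many $\la$, hence finitely many modes by (ii). They are absorbed by increasing $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:res}{\rm(b)(iv)}]
Let $\la\in\Sigma_1\setminus\{0\}\subset\Sigma_2$, and again $m\ge1$. By \eqref{eq:mod2}, each pair $(n,k)$ carries at most one such $\la$. Moreover $k$ is even, because for odd $k$ the right-hand side of \eqref{eq:mod2} does not vanish at $0$.

If $k=2$, then $n\la^2-2\la-\frac{n-2}{2n-1}=0$, so $(n^2-1)(2n-1)$ is a square. The greatest common divisor of the two factors divides $3$, and $n^2-1$ is not a square. Hence $n^2-3j^2=1$ for some integer $j$. The solutions of this Pell equation grow geometrically, so their contribution is finite.

Let $k\ge4$ and $N=n+m+1=2m+k+1$. Suppose that a prime $p>k+1$ divides $N$ with exponent $v$. It divides no $N+i$ with $1\le i<k$. It divides no $m+i$ with $0\le i<k$ either, since $N-2(m+i)=k+1-2i$ is odd and at most $k+1$ in modulus. So all coefficients in \eqref{eq:hyp} have $p$-adic valuation $v$, except the constant one, which equals $1$. By the Newton polygon, every root $\beta$ has valuation $-v/k$. As ours is rational, $k$ divides $v$.

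Thus $N$ is the product of a $k$-th power and of an integer whose prime factors are at most $k+1$. For fixed $k$ this gives
\[
\sum N^{-1/3}\le\sum_{j\ge1}j^{-4/3}\prod_{p\le k+1}(1-p^{-1/3})^{-1}\le e^{Ck^{2/3}} .
\]
Finally $N\le2n$, and $n\ge e^{k/C_0}$ by (iii). So $n^{-2/5}\le CN^{-1/3}e^{-k/(15C_0)}$, and the sum over $k$ converges.
\end{proof}

\section{Proof of the results in the inviscid case}\label{s:euler}

\subsection{Uniform existence and convergence}

\begin{proof}[Proof of Theorem \ref{t:conv}]
We use the Galerkin scheme on $\bigoplus_{d\le N}H_d$, both for \eqref{eq:main} and for \eqref{eq:lim}. The operator $L$ is skew-adjoint on $X^s$, so \eqref{eq:tame} gives, in both cases,
\begin{equation}\label{eq:apriori}
\frac d{dt}\|u\|_s\le C_s\|u\|_7\|u\|_s\qquad(s\ge1).
\end{equation}
By compactness we obtain smooth solutions on an interval of length $c/\|\uin\|_7$. They are unique by the $L^2$ estimate, they conserve the $L^2$ norm, and they can be continued as long as $\|\cdot\|_7$ stays bounded.

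Fix $T<T_{\rm res}$ and let $R=1+\sup_{[0,T]}\|U\|_7$. The filtered field $v_\ep=S_{-t/\ep}u_\ep$ satisfies
\[
\frac d{dt}\langle v_\ep,\psi\rangle+b(S_{t/\ep}v_\ep,S_{t/\ep}v_\ep,S_{t/\ep}\bar\psi)=0 .
\]
Let $t_\ep\le T$ be the largest time such that $\|v_\ep\|_7\le R$ on $[0,t_\ep]$. On that interval $v_\ep$ and $\partial_tv_\ep$ are bounded in every $X^s$, by \eqref{eq:apriori} and \eqref{eq:crude}. Along a subsequence, $t_\ep\to t_*$ and $v_\ep(\min(\cdot,t_\ep))$ converges in every $C([0,T];X^s)$.

Approximating the limit by its polynomial truncations and applying the Riemann-Lebesgue lemma, we see that it solves \eqref{eq:lim} on $[0,t_*]$. So it equals $U$ there, and $\|v_\ep(t_\ep)\|_7\to\|U(t_*)\|_7<R$. This forces $t_\ep=T$ for small $\ep$. By uniqueness the whole family converges, and the stated convergence follows because $S_\tau$ is unitary on each $X^s$.

Proposition \ref{p:cancel} shows that $\Pi_0U$ is constant in time. The other components of $S_{t/\ep}U$ tend weakly to zero.
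\end{proof}

The same compactness argument, applied to solutions of \eqref{eq:lim} with converging data, shows that $T_{\rm res}$ is lower semicontinuous on $X^\infty$. Hence $\{T_{\rm res}=\infty\}$ is a $G_\delta$ set.

\subsection{Global solutions of the limit system}

\begin{proof}[Proof of Theorem \ref{t:life}]
Suppose that $U=P+W$, where $P$ is bounded in every $X^s$ on $[0,T_{\rm res}[$ and no resonant triple is made of frequencies of $W$ only. Then $\br(W,W,\mc N^{14}W)=0$, and Lemma \ref{l:tame} gives
\[
|\br(U,U,\mc N^{14}U)|=\big|\br(P,U,\mc N^{14}U)+\br(W,P,\mc N^{14}U)+\br(W,W,\mc N^{14}P)\big|\le C(1+\|U\|_7^2).
\]
By Gronwall's lemma, $T_{\rm res}=\infty$. It remains to find such a splitting.

In case (a) we take $P=\Pi_0U=\Pi_0\uin$ and use Theorem \ref{t:res}(a). The same choice works for axisymmetric data in the ball. Indeed $U$ stays axisymmetric by uniqueness, so all frequencies of $W$ are odd.

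Let now $\uin$ be a polynomial field in the ball, and let $\Gamma$ be the additive group generated by its finitely many frequencies. By \eqref{eq:bres}, the Galerkin approximations only have frequencies in $\Gamma$, and so does $U$. The group $\Gamma$ lies in a fractional ideal of a number field, so its image under the Minkowski embedding is discrete. All conjugates of a frequency lie in $]-1,1[$. Therefore $\Gamma$ contains finitely many frequencies.

By Theorem \ref{t:res}(b)(ii), the exceptional ones span a finite-dimensional space of polynomials. We let $P$ be the sum of $\Pi_0\uin$ and of the projection of $U$ on that space. It is bounded in every $X^s$ by conservation of energy, and all frequencies of $W$ are odd. Since polynomial fields are dense in $X^\infty$, the proof is complete.
\end{proof}

\section{Proof of the result in the viscous case}\label{s:ns}

Here $\Omega=\B$ and $\nu>0$. Since $\Pi_\la$ commutes with $\mc N$, we have $\|u\|_1^2=\sum_\la\|u_\la\|_1^2\le C\|u\|_{\mc V}^2$.

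\subsection{Analysis of the convective term}

Call a mode \emph{thin} if $m\ne0$ and $k\le C_0\log n$. By Theorem \ref{t:res}, all modes with frequency in $\Sigma_2$ are thin. We prove in the appendix that normalised thin modes satisfy
\begin{equation}\label{eq:thin}
\|\varphi\|_{L^\infty}\le Cn^{4/5},\qquad\|\varphi\|_{L^4}\le Cn^{2/5},\qquad\|\nabla\varphi\|_{L^4}\le Cn^{7/5}.
\end{equation}

\begin{lemma}\label{l:bil}
Let $f$ and $g$ be combinations of thin modes with $N\le n<2N$ and $N'\le n'<2N'$ respectively. Then, for $i=0,1$ and $\vartheta=9/20$,
\[
\Big(\sum_{\mu\ne0}\Big\|\sum_{\la+\la'=\mu}\nabla^if_\la\otimes g_{\la'}\Big\|^2\Big)^{1/2}\le C\,N^i(NN')^\vartheta\,\|f\|\,\|g\| .
\]
\end{lemma}

\begin{proof}
Fix $\mu\ne0$ and an integer $M$. We first count the pairs of modes with $m,m'\neq0$, $k,k'\le K$, $m+m'=M$ and $\la+\la'=\mu$. The expression
\[
p_k(n,x)=[z^k]\,(1+\alpha z)^{n-1}(1-\beta z)^{n+1}
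\]
is a polynomial of degree at most $k$ in each of $n$ and $x$, and its coefficient of $n^k$ is $x^k/k!$. Fix $k$, $k'$ and the signs $\sigma,\sigma'$ of $m,m'$. Then $n'=\pm n+{\rm const}$, and $\la$ is a common root of $p_k(n,\sigma x)$ and $p_{k'}(n',\sigma'(\mu-x))$. Their resultant in $x$ is a polynomial in $n$ of degree at most $2kk'$. Its coefficient of $n^{2kk'}$ is a non-zero multiple of ${\rm Res}(x^k,(\mu-x)^{k'})$, which is not zero because $\mu\ne0$. So there are at most $2kk'$ values of $n$, each with at most $k$ values of $\la$. In total there are at most $8K^5$ pairs.

Now expand $f$ and $g$ in modes. The tensors $\nabla^i\varphi\otimes\varphi'$ with different values of $m+m'$ are orthogonal. Each has norm at most $CN^i(NN')^{2/5}$, by \eqref{eq:thin}. We conclude by the Cauchy-Schwarz inequality for each $(\mu,M)$, with $K=C_0\log(2NN')$.
\end{proof}

The next estimate has the same form as in two space dimensions.

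\begin{proposition}\label{p:2d}
The form $\br$ extends continuously to $\mc V^3$, and
\begin{equation}\label{eq:2d}
|\br(u,v,w)|\le C\,\|v\|_{\mc V}\big(\|u\|\,\|w\|_{\mc V}+\|u\|_{\mc V}\|w\|\big).
\end{equation}
\end{proposition}

\begin{proof}
Fields with finitely many frequencies are dense in $\mc V$, so we consider only these. We split each field into three parts, with frequencies in $\Sigma_1$, in $\Sigma_2\setminus\Sigma_1$, and elsewhere. This does not increase either norm. By Theorem \ref{t:res}(b)(i), two kinds of terms remain.

\emph{One factor has its frequencies in $\Sigma_1$.} We claim that
\begin{equation}\label{eq:linf}
\sum_{\la\in\Sigma_1}\|u_\la\|_{L^\infty}\le C\|u\|_{\mc V}.
\end{equation}
For $u_0=g(\rho)e_\theta$ we have $\|\nabla u_0\|^2=4\pi\int_0^1(|g'|^2+|g|^2/\rho^2)\,\rho\sqrt{1-\rho^2}\,d\rho$. This controls $\int_0^{1/2}|gg'|$ and $(\int_{1/2}^1|g'|)^2$, so $\|u_0\|_{L^\infty}\le C\|u_0\|_{H^1}$. For the modes with frequency in $\Sigma_1\setminus\{0\}$, estimate \eqref{eq:thin} and Theorem \ref{t:res}(b)(iv) give
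\[
\sum|\langle u,\varphi\rangle|\,\|\varphi\|_{L^\infty}\le C\Big(\sum n^2|\langle u,\varphi\rangle|^2\Big)^{1/2}\Big(\sum n^{-2/5}\Big)^{1/2}\le C\|u\|_1 .
\]
This proves \eqref{eq:linf}. We put the distinguished factor in $L^\infty$ and apply the Cauchy-Schwarz inequality to the other two. If that factor is $v$, we first move the derivative onto $w$. In each case we get \eqref{eq:2d}.

\emph{No frequency is zero, and two factors consist of thin modes.} Decompose these two factors into dyadic blocks in $n$, written $u^N$, $v^N$ or $w^N$. Since $\vartheta<1/2$,
\[
\sum_NN^\vartheta\|u^N\|\le C\big(\|u\|\,\|u\|_{\mc V}\big)^{1/2},\qquad\sum_NN^{\vartheta+1/2}\|u^N\|\le C\|u\|_{\mc V}.
\]
We apply Lemma \ref{l:bil} to the two thin factors, and the Cauchy-Schwarz inequality in the frequency of the third.

If $u$ and $w$ are thin, we get $C\|v\|_{\mc V}(\|u\|\|u\|_{\mc V}\|w\|\|w\|_{\mc V})^{1/2}$. If $v$ and $w$ are thin, we let the derivative fall on the block of smaller index. It costs $\min(N,N')\le(NN')^{1/2}$, and we get $C\|u\|\|v\|_{\mc V}\|w\|_{\mc V}$.

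If $u$ and $v$ are thin, the pairs $(u^N,v^{N'})$ with $N'\le N$ give $C\|u\|_{\mc V}\|v\|_{\mc V}\|w\|$ in the same way. For $N'>N$ we move the derivative onto $w$ and obtain
\[
C\|w\|_{\mc V}\sum_{N<N'}(NN')^\vartheta\|u^N\|\,\|v^{N'}\|\le C\|w\|_{\mc V}\|u\|\sum_{N'}(N')^{2\vartheta}\|v^{N'}\|\le C\|w\|_{\mc V}\|u\|\,\|v\|_{\mc V}.
\]
All these quantities are bounded by the right-hand side of \eqref{eq:2d}.
\end{proof}

\subsection{The limit system}

\begin{lemma}\label{l:lim}
For $\uin\in H$, system \eqref{eq:lim} has at most one solution. It is continuous in $H$, it satisfies the energy equality, and for every $T>0$
\begin{equation}\label{eq:holder}
\|U(t)\|^2-\|U(T)\|^2=o\big(\sqrt{T-t}\,\big)\qquad\text{as }t\uparrow T .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:2d}, $|\br(U,U,\psi)|=|\br(U,\psi,U)|\le C\|U\|\|U\|_{\mc V}\|\psi\|_{\mc V}$. So $\partial_tU\in L^2_{\rm loc}([0,\infty[;\mc V')$, which gives continuity and the energy equality. The difference $W$ between another solution and $U$ satisfies
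\[
\frac12\frac d{dt}\|W\|^2+\nu\mc D_{\rm res}(W,W)=-\br(W,U,W)\le C\|W\|\,\|W\|_{\mc V}\|U\|_{\mc V}.
\]
By the inequalities of Korn and Gronwall, $\|W(T)\|^2+\int_t^T\|W\|_{\mc V}^2\le C_T\|W(t)\|^2$ for $t\le T$. This proves uniqueness.

Now take $W=U(\cdot+\eta)-U$ with $0<\eta<1$. We have $\int_0^T\|W\|^2\le\|W\|_{L^2\mc V}\|W\|_{L^2\mc V'}\le C_T\eta$. Averaging the previous bound over $t\in[0,\delta]$ gives $\int_\delta^T\|W\|_{\mc V}^2\le C_T\eta/\delta$. So the function $t\mapsto\|U(t)\|_{\mc V}$ belongs to $H^{1/4}_{\rm loc}(]0,\infty[)\subset L^4_{\rm loc}(]0,\infty[)$. The left-hand side of \eqref{eq:holder} is at most $C\sqrt{T-t}\,(\int_t^T\|U\|_{\mc V}^4)^{1/2}$, and the claim follows.
\end{proof}

\begin{lemma}\label{l:leray}
Let $\ep_j\to0$, and let $u_j$ be Leray solutions whose data converge to $\uin$ in $H$. Then $v_j=S_{-t/\ep_j}u_j$ converges in $H$, uniformly on bounded time intervals, to a solution $U$ of \eqref{eq:lim}.
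\end{lemma}

\begin{proof}
We work on an interval $[0,T]$. For $\psi\in E_\la\cap V$,
\begin{equation}\label{eq:filt}
\frac d{dt}\langle v_j,\psi\rangle=-e^{-i\la t/\ep_j}\big(\nu\mc D(u_j,\psi)-b(u_j,\bar\psi,u_j)\big).
\end{equation}
By \eqref{eq:energy}, the right-hand side is bounded in $L^{4/3}(0,T)$, and $v_j$ is bounded in $L^\infty H\cap L^2X^1$. So a subsequence converges to some $U$, weakly in $H$ uniformly in time, and strongly in $L^2H$.

It follows from the Riemann-Lebesgue lemma that $e^{-i\la t/\ep_j}u_j\rightharpoonup U_\la$ in $L^2H$. This sequence is bounded in $L^2V$, so it converges weakly there too. For a finite set $F$ of frequencies, put $u_j^F=\sum_{\la\in F}e^{i\la t/\ep_j}U_\la$. Both $\int_0^t\mc D(u_j,u_j^F)$ and $\int_0^t\mc D(u_j^F,u_j^F)$ tend to $\sum_{\la\in F}\int_0^t\mc D(U_\la,U_\la)$. Expanding $\mc D(u_j-u_j^F,u_j-u_j^F)\ge0$, we get
\begin{equation}\label{eq:lsc}
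\int_0^t\mc D_{\rm res}(U,U)\le\liminf_j\int_0^t\mc D(u_j,u_j).
\end{equation}
Hence $U\in L^2\mc V$, and $\limsup_j\|u_j^F\|_{L^2H^1}$ is bounded independently of $F$.

By interpolation between $L^2$ and $H^1$, the quantity $\limsup_j\|u_j-u_j^F\|_{L^2L^4}$ tends to zero as $F$ exhausts the frequencies. We may therefore replace $u_j$ by $u_j^F$ in the convective term of \eqref{eq:filt}. We let $j\to\infty$, and then enlarge $F$ using \eqref{eq:2d}. This shows that $U$ solves \eqref{eq:lim}. By uniqueness, the whole sequence converges.

Finally, let $t_j\to t$. From \eqref{eq:energy}, \eqref{eq:lsc} and the energy equality for $U$, we get $\limsup\|v_j(t_j)\|\le\|U(t)\|$. Since $v_j(t_j)\rightharpoonup U(t)$, the convergence is strong. This is the uniform convergence we claimed.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{t:ns}]
The assertions about $U$ are contained in Lemmas \ref{l:lim} and \ref{l:leray}. We first show that, for every $R'>0$, one has $T_\ep>2$ whenever $\|\uin\|_{H^1}\le R'$ and $\ep$ is small enough in terms of $R'$.

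Suppose not. Then there are $\ep_j\to0$ and solutions $u_j$, with data bounded by $R'$ in $H^1$, which blow up at times $T_j\le2$. After extraction, the data converge in $H$ and $T_j\to T$. Let $\Phi_j$ be as in Proposition \ref{p:blow}. The energy equality before $T_j$, weak continuity at $T_j$ and Korn's inequality give
\[
\Phi_j(t)\le C\big(\|u_j(t)\|^2-\|u_j(T_j)\|^2\big)+C(T_j-t)\qquad\text{for }t<T_j .
\]
By Lemma \ref{l:leray}, the right-hand side tends to $C(\|U(t)\|^2-\|U(T)\|^2)+C(T-t)$. If $T=0$, we take $t=0$ and find $\Phi_j(0)\to0$, against the first bound of Proposition \ref{p:blow}. If $T>0$, the second bound gives
\[
c\sqrt{T-t}\le C\big(\|U(t)\|^2-\|U(T)\|^2\big)+C(T-t)\qquad\text{for all }t<T,
\]
against \eqref{eq:holder}.

Now let $\|\uin\|_{H^1}\le R$. If the solution is strong on $[0,t_0+2]$, the energy equality provides $t_1\in[t_0+1,t_0+2]$ with $\|u_\ep(t_1)\|_{H^1}\le C_2R$, where $C_2=C_2(\nu)\ge1$. We apply the first step with $R'=C_2R$, starting from $0$, then from $t_1$, and so on. Each restart advances the time by at least $1$, so $T_\ep=\infty$.
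\end{proof}

\appendix
\section{Appendix -- Bounds for thin modes}

We prove \eqref{eq:thin}. We may assume that $n$ is large and $m>0$. Each of the components $\varphi_1\pm i\varphi_2$ and $\varphi_3$ is a polynomial of degree at most $n-1$ of the form $e^{i\mu\theta}\rho^\mu q(\rho,x_3)$, where $|\mu-m|\le1$ and $q$ is a polynomial of degree at most $k$. Its gradient is bounded by $2n\rho^{\mu-1}|q|+\rho^\mu|\nabla q|$. Let $\varrho=(\log n)^3$ and
\[
D=\{(\rho,x_3):\ \rho\ge1-\varrho/n,\ \ \rho^2+x_3^2\le1\}.
\]

\emph{Inside $D$.} Let $J=\lceil\varrho^2\rceil$ and $\chi(\rho)=(1-\mu(1-\rho)/J)^J$. Taking logarithms, we see that $\chi\asymp\rho^\mu$ and $|\chi'|\le2n\chi$ on $D$. The polynomial $\chi q$ has degree $d\le C\varrho^2$.

Rescale $1-\rho$ by $\varrho/n$ and $x_3$ by $(\varrho/n)^{1/2}$. Then $D$ becomes a convex set whose diameter and inradius are of order one. On such a set, Markov's inequality \cite{Wi} states that $\|\nabla g\|_{L^\infty}\le Cd^2\|g\|_{L^\infty}$ for polynomials of degree $d$. In particular $|g|\ge\frac12\|g\|_{L^\infty}$ on a subset of area $cd^{-4}$, so $\|g\|_{L^\infty}\le Cd^2\|g\|_{L^2}$. We apply both bounds to $g=\chi q$. Since $\|\varphi\|=1$ and $D$ has area of order $(\varrho/n)^{3/2}$, we find
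\[
\rho^\mu|q|+n^{-1}\rho^\mu|\nabla q|\le\varrho^Cn^{3/4}\qquad\text{on }D .
\]

\emph{Outside $D$.} The rectangle $\{1-2/n\le\rho\le1-1/n,\ |x_3|\le n^{-1/2}\}$ lies in $D$, and $\rho^\mu\ge c$ on it. So $|q|\le n$ there. Chebyshev's bound on the growth of polynomials, applied in each variable, gives $|q|+|\nabla q|\le(Cn)^{2k+2}$ on $[0,1]\times[-1,1]$. On the other hand, $\rho^{\mu-1}\le e^{-\varrho/2}$ outside $D$. Since $k\log n=o(\varrho)$, we get $|\varphi|+|\nabla\varphi|\le1$ in that region.

The solid generated by $D$ has volume at most $C(\varrho/n)^{3/2}$. Hence
\[
\|\varphi\|_{L^\infty}\le\varrho^Cn^{3/4},\qquad\|\varphi\|_{L^4}+n^{-1}\|\nabla\varphi\|_{L^4}\le\varrho^Cn^{3/8},
\]
which implies \eqref{eq:thin}.

\end{document}
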